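\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\et}{{\rm et}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill $Q.E.D.$\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}

\title{The Bass--Tate conjecture for surfaces over finite fields}
\author{Claude}
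\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the third Milnor $K$-group of a field of transcendence degree
two over a finite field is torsion, and that the higher Milnor $K$-groups
vanish. Frobenius descent then determines the third group, and shows that
the tame kernel of a surface is finite.
\end{abstract}

\section{Introduction}
Bass and Tate asked whether the Milnor $K$-group $K_n^M(F)$ of a field is
torsion whenever $n$ exceeds the Kronecker dimension of $F$
\cite[I \S5]{BT}. In characteristic $p$ this dimension is the transcendence
degree $d$ of $F$ over $\F_p$, and they proved the statement for $d\leq 1$.
For larger $d$ it would follow from Tate's conjecture together with
Beilinson's conjecture on rational and numerical equivalence \cite{G98}.

If $F$ is the function field of a smooth projective surface $X$ over $\F_q$,
then the Bass--Tate conjecture is equivalent to the vanishing of
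$H^3_\M(X,\Q(3))$. This is known when Frobenius can be controlled in the ring
of correspondences of $X$, by work of Soul\'e \cite{So} and Kahn \cite{Kahn},
for example when $X$ is dominated by a product of curves. For arbitrary $X$,
the best result we know of is that $H^3_\M(X,\Z(3))$ is the sum of a finite
group and a uniquely divisible group, see Gupta--Krishna--Rathore \cite{GKR}
and Hiranouchi--Sugiyama \cite{HS}. We show that the divisible part is zero
for every surface, in every characteristic.

\begin{theorem}\label{main}
Let $F$ be a field of transcendence degree at most $2$ over $\F_p$. Then
$K_3^M(F)$ is torsion, and $K_n^M(F)=0$ for $n\geq 4$.
\end{theorem}

Let $G=\langle\varphi\rangle$ be the Weil group of $\F_q$, and let $\Q/\Z'$ be
the prime-to-$p$ part of $\Q/\Z$. The next theorem is the analog of the
results of Bass and Tate on $K_2$ of global function fields \cite{BT,Tate}.

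\begin{theorem}\label{structure}
Let $X$ be a smooth, projective and geometrically connected surface over
$\F_q$ with function field $F$, and let $\bar F=F\otimes_{\F_q}\bar\F_q$.
\begin{enumerate}
\item We have $K_3^M(\bar F)_G=0$ and
$$K_3^M(F)\cong K_3^M(\bar F)^G\cong
\big(K_2^M(\bar F)\otimes\bar\F_q^\times\big)^G.$$
\item The group $H^3_\M(X,\Z(3))$ is finite and isomorphic to
$H^2_\et(X,\Q/\Z'(3))$. The kernel of the tame symbol
$K_3^M(F)\to\bigoplus_{x\in X_{(1)}}K_2^M(k(x))$ is finite.
\end{enumerate}
\end{theorem}

Like Geisser \cite{G11}, we move cycles and symbols
to $\bar\F_q$, and recover the arithmetic from the action of $G$. The
coinvariants $K_n^M(\bar F)_G$ are the terms of his Kato complexes. We use the
action twice. The fixed points of large powers of $\varphi$ cut out finite
systems of linear equations between symbols, and the invariants and
coinvariants of $\varphi$ give the integral statements.

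The equations arise as follows. A homomorphism $K_3^M(\bar F)\to\Q$ defines a
function on triples of sections of a line bundle on $\bar X$. Every solution of
\begin{equation}\label{quadric}
x_0x_{\bar0}+x_1x_{\bar1}+x_2x_{\bar2}+x_3x_{\bar3}=0
\end{equation}
in such sections gives a linear relation between $32$ values of this function.
We remove from each term the part which depends on fewer than three sections.
Over a large finite field, what remains is almost pairwise orthogonal as a
function of the solution, so each term has to vanish. This is carried out in
Sections 2 and 3. It requires solutions of \eqref{quadric} which deform freely
enough, and these are constructed in Section 4.

Several of the techniques have precedents. Deducing a vanishing theorem from
a spectral gap is Garland's method \cite{Ga}, and the decomposition of a
function by the variables on which it depends is that of Efron and Stein
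\cite{ES}. Tao obtains spectral gaps from the Lang--Weil estimate in
\cite{Tao}, and Koll\'ar controls coverings by free rational curves in
\cite{Ko}. Brenner and Fischbacher-Weitz \cite{BF} transfer statements on
generic forms to arbitrary varieties by Frobenius powers.

\section{Averaging over lines}
Throughout the paper $k=\bar\F_p$, and varieties are integral. When the data
are defined over $\F_q$, we let $Q$ run through the powers of $q$. Implied
constants depend on the data, but not on $Q$ or on the rational points under
consideration. We use the Lang--Weil estimate \cite{LW} in the following form.
For a morphism of schemes of finite type over $\F_q$, a fiber of dimension at
most $D$ over an $\F_Q$-point has $\nu Q^D+O(Q^{D-1/2})$ points over $\F_Q$.
Here $\nu=O(1)$ is the number of its geometric irreducible components of
dimension $D$ which are defined over $\F_Q$.

Let $P=\P^m$. A family of lines is a morphism $\gamma:\Lambda\times\P^1\to P$
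such that each $\gamma(\lambda,-)$ is a linear embedding. We write
$\ell_\lambda$ for its image.

\begin{lemma}\label{line}
Let $\gamma:\Lambda\times\P^1\to P$ be a family of lines, with $\Lambda$ a
smooth variety over $k$. If $\gamma$ is smooth, then $k(P)$ is separably closed
in $k(\Lambda\times\P^1)$.
\end{lemma}

\proof
Let $P'$ be the normalization of $P$ in a finite separable subextension. By
normality, $\gamma$ lifts to $\gamma':\Lambda\times\P^1\to P'$. Let $z$ be a
closed point of $\Lambda\times\P^1$. Since $\gamma$ is smooth at $z$, the map
$\hat\O_{P,\gamma(z)}\to\hat\O_{P',\gamma'(z)}$ has a retraction. Both rings
are domains of dimension $m$, so it is an isomorphism. Thus $\gamma'$ lands in
the open set $P''\subseteq P'$ on which $P'\to P$ is \'etale.

The morphism $\Hom(\P^1,P'')\to\Hom(\P^1,P)$ is \'etale by the infinitesimal
criterion, and its image contains a linear embedding. Hence a general line of
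$P$ lifts to $P'$. On the other hand, the preimage of a general line is
irreducible by Bertini's theorem \cite[Thm.~6.3]{Jo}, and generically \'etale
of degree $[k(P'):k(P)]$ over the line. So this degree is $1$.
\proofend

Now let $B$ be a scheme of finite type over $\F_q$, and let $\Lambda\to B$ be
smooth, of finite type and of pure relative dimension $d$. Let
$\gamma:\Lambda\times\P^1\to P$ be a family of lines over $\F_q$, and let
$L\subseteq\Lambda\times\P^1$ be open.

\begin{proposition}\label{gap}
Assume the following for all $b\in B(k)$.
\begin{enumerate}
\item The morphism $\gamma:\Lambda_b\times\P^1\to P$ is smooth.
\item For every $x\in P(k)$ and every connected component $T$ of
$L_b\cap\gamma^{-1}(x)$, the lines $\ell_\lambda$ with $(\lambda,c)\in T$
span $P$.
\end{enumerate}
Then there are numbers $\epsilon(Q)$ tending to $0$ such that, for all
$b\in B(\F_Q)$ and all $\xi:P(\F_Q)\to\R$ with $\sum_x\xi(x)=0$,
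$$Q^{-d}\sum_{\lambda\in\Lambda_b(\F_Q)}
\Big(Q^{-1}\sum_{c:\,(\lambda,c)\in L(\F_Q)}\xi(\gamma(\lambda,c))\Big)^2
\leq\epsilon(Q)\,Q^{-m}\sum_{x}\xi(x)^2.$$
\end{proposition}

\proof
Fix $b$ and $x\in P(k)$. We define schemes $Z_i$ of chains of $i$ lines
starting at $x$, with endpoint maps $\rho_i:Z_i\to P$. Let $Z_0=\{x\}$ and
$Z_i^+=Z_i\times_PL_b$, and put
$$Z_{i+1}=\{(z,\lambda,c,c')\in Z_i^+\times\P^1\mid(\lambda,c')\in L_b\},
\qquad \rho_{i+1}(z,\lambda,c,c')=\gamma(\lambda,c').$$
By a), $Z_i^+\to Z_i$ is smooth, and $Z_i$ is empty or smooth of pure dimension
$ie$, where $e=d+2-m$. Every component $Z'$ of $Z_{i+1}$ is dense in
$Z^+\times\P^1$ for a component $Z^+$ of $Z_i^+$, and $Z^+$ dominates a
component $Z$ of $Z_i$.

{\it Step 1: Every component of $Z_m$ dominates $P$.}
Let $Y$ and $Y'$ be the closures of $\rho_i(Z)$ and $\rho_{i+1}(Z')$. Then $Y'$
contains $\ell_\lambda$ for all $(z,\lambda,c)\in Z^+$, and so contains $Y$.
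Suppose that $Y'=Y\neq P$. Choose $z$ in the image of $Z^+$ such that
$y=\rho_i(z)$ is a smooth point of $Y$. The fiber of $Z^+$ over $z$ contains a
connected component of $L_b\cap\gamma^{-1}(y)$. The corresponding lines pass
through $y$ and lie in $Y$, hence in the projective tangent space of $Y$ at
$y$. This contradicts b). So the dimension of the image grows at each step
until it reaches $m$.

{\it Step 2: Every component $Z'$ of $Z_{m+1}$ dominates $P$ with geometrically
irreducible generic fiber.}
By Step 1, $Z\to P$ is generically flat, so $Z^+$ dominates a component
$\Lambda_1$ of $\Lambda_b$. Choose a variety $\Lambda'$, \'etale over
$\Lambda_1$, whose function field is the separable closure of $k(\Lambda_1)$ in
$k(Z^+)$. Then $k(\Lambda'\times\P^1)$ is separably closed in
$k(Z^+\times\P^1)=k(Z')$. By a) and Lemma \ref{line}, $k(P)$ is separably closed
in $k(\Lambda'\times\P^1)$, hence in $k(Z')$.

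{\it Step 3: Counting.}
Let $b$ and $x$ be $\F_Q$-rational, and put $D=(m+1)e$. Call $y\in P$ regular
if every geometric component of $Z_{m+1}$ meets $\rho_{m+1}^{-1}(y)$ in an
irreducible set of dimension $D-m$. This is a constructible condition on
$(b,x,y)$, as one sees by separating the components over \'etale covers of the
strata of a stratification of $B\times P$ and applying \cite[\S9.5, \S9.7]{EGA}.
By Step 2, the other points $y$ form a set of dimension less than $m$, whose
preimage has dimension less than $D$. They account for $O(Q^{m-1})$ and
$O(Q^{D-1})$ rational points, respectively. Let $\nu(x)$ be the number of
geometric components of $Z_{m+1}$ defined over $\F_Q$. The Lang--Weil estimate
for the regular fibers gives
\begin{equation}\label{count}
\sum_{y\in P(\F_Q)}\big|\#\rho_{m+1}^{-1}(y)(\F_Q)-\nu(x)Q^{D-m}\big|
=O(Q^{D-1/2}).
\end{equation}

Consider the matrix indexed by $P(\F_Q)$ with entries
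$$K(x,y)=Q^{-e}\,\#\{(\lambda,c,c')\mid(\lambda,c),(\lambda,c')\in L_b(\F_Q),\
\gamma(\lambda,c)=x,\ \gamma(\lambda,c')=y\}.$$
It is symmetric and positive semidefinite, and the left hand side in the
proposition is $Q^{-m}\langle K\xi,\xi\rangle$. We have
$K^{m+1}(x,y)=Q^{-D}\#\rho_{m+1}^{-1}(y)(\F_Q)$. Write
$K^{m+1}(x,y)=\nu(x)Q^{-m}+E(x,y)$. The absolute row sums of $E$ are
$O(Q^{-1/2})$ by \eqref{count}. Its absolute column sums are $O(1)$, because
$K^{m+1}$ is symmetric with nonnegative entries and bounded row sums. By Schur's
test, $E$ has operator norm $O(Q^{-1/4})$. If $\xi$ has sum zero and
$\langle\xi,\xi\rangle=1$, then $K^{m+1}\xi=E\xi$, and convexity gives
$$\langle K\xi,\xi\rangle^{m+1}\leq\langle K^{m+1}\xi,\xi\rangle=O(Q^{-1/4}).$$
\proofend

\section{Relations between symbols}
Let $X$ be an integral projective surface over $k$ and $M$ a line bundle on $X$.
Put $V=H^0(X,M)$ and $V_2=H^0(X,M^2)$, and let $P\cong\P^m$ be the space of
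lines in $V$. Let $R\subseteq V^8$ be the scheme of solutions $r=(x_a)$ of
\eqref{quadric}. The index $a$ runs through $0,\dots,3,\bar0,\dots,\bar3$, and
$\bar{\bar a}=a$.

A set $I$ of indices is {\it transversal} if it contains no pair $a,\bar a$.
A {\it frame} is an ordered transversal set $(i,j,v,w)$ of four indices. On the
locus where all $x_a$ are nonzero we have projections $p_I:R\to P^I$.

\begin{definition}\label{good}
A solution $r\in R(k)$ is good if the following holds for every frame
$(i,j,v,w)$.
\begin{enumerate}
\item The sections $x_v,x_w$ are linearly independent, and for all
$(c,c')\neq(0,0)$,
$$x_iV+x_jV+x_vV+x_wV+(c'x_{\bar v}-cx_{\bar w})V=V_2.$$
\item On the irreducible component through $r$ of the fiber of
$p_{\{i,j,v\}}$, the values of the coordinate $x_w$ span $V$.
\end{enumerate}
\end{definition}

The following lemma shows in particular that the component in b) is unique.

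\begin{lemma}\label{open}
The good solutions form an open subscheme $\Omega\subseteq R$, which is smooth
of pure dimension $D=8\dim V-\dim V_2$. For every frame and every
$(c,c')\neq(0,0)$, the map
$$r\mapsto([x_i],[x_j],[cx_v+c'x_w])\in P\times P\times P$$
is smooth at each point satisfying a).
\end{lemma}

\proof
Condition a) is open because $\P^1$ is proper. Restrict the differential of
the left hand side of \eqref{quadric} to the tangent vectors with
$\dot x_i=\dot x_j=c\dot x_v+c'\dot x_w=0$. Its image is the sum in a). Hence
this left hand side together with $(x_i,x_j,cx_v+c'x_w)$ defines a map
$V^8\to V_2\times V^3$ which is smooth at $r$. This proves the assertions on
smoothness and dimension.

On the locus where a) holds, consider the pairs $(r,[\theta])$ with
$0\neq\theta\in V^\vee$ such that $\theta(x_w)$ vanishes on the component in b).
This means that $\theta(x_w)$ vanishes at $r$ in all the vector bundles of
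relative principal parts of $p_{\{i,j,v\}}$, which is a closed condition. The
projection which forgets $[\theta]$ is proper, so b) is open.
\proofend

\begin{proposition}\label{box}
Let $z_a^\pm\in V$ be nonzero for $a=1,2,3$. Assume that each of the eight
points $([z_1^\pm],[z_2^\pm],[z_3^\pm])$ lies in $p_{\{1,2,3\}}(\Omega)$. Then
$$\{z_1^+/z_1^-,\ z_2^+/z_2^-,\ z_3^+/z_3^-\}\in K_3^M(k(X))$$
is torsion.
\end{proposition}

\proof
It suffices to show that the symbol is killed by every homomorphism
$\psi:K_3^M(k(X))\to\Q$. Fix $0\neq s\in V$ and put
$f(x,y,z)=\psi\{x/s,y/s,z/s\}$. As $k^\times$ is torsion, $f$ is a function on
the $k$-points of $P\times P\times P$.

For $r\in\Omega(k)$ let $u_a=x_ax_{\bar a}/s^2$, $0\leq a\leq3$. The elements
$-u_1/u_0$, $-u_2/u_0$, $-u_3/u_0$ have sum $1$, so their symbol vanishes
\cite[Lemma 1.3]{Mi}. Modulo torsion, this says
$$\{u_1,u_2,u_3\}-\{u_0,u_2,u_3\}-\{u_1,u_0,u_3\}-\{u_1,u_2,u_0\}=0.$$
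Expanding, we obtain
\begin{equation}\label{relation}
\sum_{|I|=3}\pm f\circ p_I=0\qquad\text{on }\Omega(k),
\end{equation}
where each of the $32$ transversal triples occurs once.

Choose $\F_q$ such that $V$, $V_2$, the multiplication, $\Omega$, and a good
solution above each of the eight points are defined over $\F_q$. From now on
$I$ and $J$ denote transversal sets with at most three elements; there are $65$
of them. Let $U_I=p_I(\Omega(\F_Q))$. Let $H_I\subseteq\R^{U_I}$ be the
orthogonal complement, for the counting measure, of the functions pulled back
from the sets $U_{I-\{v\}}$, $v\in I$. We extend elements of $H_I$ by zero to
$P^I(\F_Q)$. Their sum over any one of the variables is then zero.

By induction on $|I|$, every function on $U_I$ is a sum of pull-backs of
elements of the $H_J$, $J\subseteq I$. So \eqref{relation} takes the form
\begin{equation}\label{pure}
\sum_I\xi_I\circ p_I=0\quad\text{on }\Omega(\F_Q),\qquad\xi_I\in H_I,
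\end{equation}
where $\xi_{\{1,2,3\}}$ is the orthogonal projection of $f$ to $H_{\{1,2,3\}}$.
We will show that all $\xi_I$ vanish if $Q$ is large. Then $f$ is, on
$U_{\{1,2,3\}}$, a sum of functions each of which omits one variable. Its
alternating sum over the eight points is therefore zero, and this sum is the
value of $\psi$ on our symbol.

Put $|\xi_I|^2=Q^{-m|I|}\sum\xi_I^2$, and give functions on $\Omega(\F_Q)$ the
inner product $\langle g,g'\rangle=Q^{-D}\sum gg'$, with norm $\|\cdot\|$. We
omit $p_I$ from the notation. The map $p_I:\Omega\to P^I$ is smooth, so a fiber
with a rational point has a geometrically irreducible component defined over
$\F_Q$. By Lang--Weil, for large $Q$,
\begin{equation}\label{norms}
\tfrac12|\xi_I|^2\leq\|\xi_I\|^2\leq O(1)\,|\xi_I|^2.
\end{equation}
We claim that, uniformly in the functions,
\begin{equation}\label{orth}
|\langle\xi_I,\xi_J\rangle|\leq o(1)\,|\xi_I|\,|\xi_J|
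\qquad\text{for }I\neq J.
\end{equation}
Granting this, the square of the norm of \eqref{pure} gives
$0\geq(\frac12-o(1))\sum_I|\xi_I|^2$, and we are done.

To prove \eqref{orth}, we can assume that there is an index $v\in I-J$. Choose a
frame $(i,j,v,w)$ with $I\subseteq\{i,j,v\}$. Since $J$ is transversal, we can
replace $w$ by $\bar w$ if necessary and assume that $\bar w\notin J$. The
additive group acts on $R$ by
$$\sigma_c:\quad x_v\mapsto x_v+cx_w,\qquad
x_{\bar w}\mapsto x_{\bar w}-cx_{\bar v},$$
leaving the other six coordinates fixed. In particular it fixes $\xi_J$. For
$r\in\Omega(\F_Q)$, let $A\xi_I(r)$ be the mean of $\xi_I(\sigma_cr)$ over those
$c\in\F_Q$ with $\sigma_cr\in\Omega$. There are $Q-O(1)$ such $c$. Summing orbit
by orbit, we find
$\langle\xi_I,\xi_J\rangle=\langle A\xi_I,\xi_J\rangle$.

We apply Proposition \ref{gap} to $\Lambda=\Omega$, mapping to $B=P\times P$ by
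$p_{\{i,j\}}$, and to
$$\gamma(r,[c:c'])=[cx_v+c'x_w],\qquad
L=\{(r,[1:c])\mid r\in\Omega,\ \sigma_cr\in\Omega\}.$$
Hypothesis a) holds by Lemma \ref{open}. The map $(r,[1:c])\mapsto(\sigma_cr,c)$
identifies $L_b\cap\gamma^{-1}(x)$ with an open subset of
$(\Omega\cap p_{\{i,j,v\}}^{-1}(b,x))\times\A^1$. It does not change $x_w$, and
$[x_w]$ lies on $\ell_r$. So hypothesis b) follows from Definition \ref{good}b).

Regard $\xi_I$ as a function on $P^{\{i,j,v\}}(\F_Q)$. For each $b$, its sum over
the last variable is zero. We multiply the estimate of Proposition \ref{gap} by
$Q^{-2m}$ and sum over $b$. As $d=D-2m$, this gives
$\|A\xi_I\|^2\leq O(\epsilon(Q))\,|\xi_I|^2$. Now \eqref{orth} follows from the
Cauchy--Schwarz inequality and \eqref{norms}.
\proofend

\section{Existence of good solutions}
We first construct a solution on $Y=\P^1\times\P^1$ which satisfies
surjectivity conditions in a slightly lower degree than required. This margin
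will allow us to pull it back to any finite cover of $Y$.

\subsection{The case $\P^1\times\P^1$}
Let $s_0,s_1$ and $t_0,t_1$ be the coordinates of $Y$, and let
$S_n=H^0(Y,\O(n,n))$. We index monomials by the exponents of $s_0$ and $t_0$.
Fix $h=101$; we only use that $h$ is odd and large. A matrix with entries in
$S_h$, with $n'$ rows and $n$ columns, is {\it full} if the induced map
$S_{h-2}^{n}\to S_{2h-2}^{n'}$ is surjective. This is an open condition.

The four forms $c_{ij}=s_i^ht_j^h$ satisfy
$$c_{00}c_{11}=c_{01}c_{10},\qquad\sum c_{ij}S_h=S_{2h}.$$
The quotient $C=S_{2h-2}/\sum c_{ij}S_{h-2}$ has dimension $4h-3$. A basis is
given by the monomials $(a,b)$ with $a=h-1$ or $b=h-1$.

\begin{lemma}\label{pair}
There are $y,y'\in S_h$ such that the map $S_{h-2}\to C\oplus C$,
$g\mapsto(yg,y'g)$, is surjective. In particular, every nontrivial linear
combination of $y$ and $y'$ maps $S_{h-2}$ onto $C$.
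\end{lemma}

\proof
For $0\neq\omega\in C^\vee$, let $\rho(\omega)$ be the rank of the pairing
$(y,g)\mapsto\omega(yg)$ on $S_h\times S_{h-2}$. Let $(a,b)$ be the
lexicographically largest monomial on which $\omega$ is nonzero. Its
factorizations into a monomial of $S_h$ and a monomial of $S_{h-2}$ index a
triangular submatrix of the pairing with nonzero diagonal. Hence
$$\rho(\omega)\geq n(a)n(b),\qquad n(a)=\min(a+1,\,h-1,\,2h-1-a).$$
Thus $\rho(\omega)\geq h-1$ always, and $\rho(\omega)\geq10(h-1)$ unless $(a,b)$
is one of the $36$ basis monomials with $\min(n(a),n(b))\leq9$. The closed cone
$\Sigma=\{\omega\mid\rho(\omega)<10(h-1)\}$ therefore meets a subspace of
codimension $36$ only in $0$, so $\dim\Sigma\leq36$.

The pair $(y,y')$ fails to have the required property if and only if
$\omega(yg)+\omega'(y'g)=0$ for some $(\omega,\omega')\neq0$ and all $g$. For
fixed $(\omega,\omega')$, this defines a subspace of $S_h\oplus S_h$ of
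codimension at least $\max(\rho(\omega),\rho(\omega'))$. The pairs in
$\Sigma\times\Sigma$ form a family of dimension at most $72$, and give
codimension at least $100$. The remaining pairs form a family of dimension at
most $8h-6=802$, and give codimension at least $1000$. So the union of all these
subspaces is not dense.
\proofend

Let $R_Y\subseteq S_h^8$ be the scheme of solutions of \eqref{quadric}, and let
$R^\circ\subseteq R_Y$ be the open subset on which
$x_0S_h+\dots+x_3S_h=S_{2h}$. It is a vector bundle over an open subset of
$S_h^4$. Hence $R^\circ$ is irreducible, and so are the nonempty fibers of
$(x_1,x_2,x_3):R^\circ\to S_h^3$ and the fiber product
$R^\circ\times_{S_h^3}R^\circ$. Let $\Gamma$ be the group of permutations of the
eight indices which commute with $a\mapsto\bar a$. It acts on $R_Y$, and is
transitive on frames.

\begin{proposition}\label{model}
There is a point of $R_Y(k)$ such that each of its $\Gamma$-translates $r=(x_a)$
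lies in $R^\circ$ and has the following properties.
\begin{enumerate}
\item The forms $x_0,\dots,x_3$ are linearly independent, and $x_1,x_2,x_3$ have
no common zero.
\item The row $(x_0,x_1,x_2,x_3,cx_{\bar0}+c'x_{\bar3})$ is full for all
$(c,c')\neq(0,0)$.
\item There is a point $r'=(x'_a)\in R^\circ$ with $x_a'=x_a$ for $a=1,2,3$ such
that
\begin{equation}\label{matrix}
\begin{pmatrix}
x_{\bar0}&x_0&x_1&x_2&x_3&0&0&0&0\\
x'_{\bar0}&0&0&0&0&x_0'&x_1&x_2&x_3
\end{pmatrix}
\end{equation}
is full.
\end{enumerate}
\end{proposition}

\proof
Choose $\epsilon_{ij}\in k^\times$ with $\epsilon_{00}=1$ and
$\epsilon_{11}\neq\epsilon_{01}\epsilon_{10}$. Let $w_0=c_{00}$, and let
$w_1,w_2,w_3$ be the forms $c_{ij}-\epsilon_{ij}w_0$ for $(i,j)\neq(0,0)$. Put
$\mathfrak a=w_1S_h+w_2S_h+w_3S_h$. The relation between the $c_{ij}$ shows that
$w_0^2\in\mathfrak a$.

It follows that $R^\circ$ contains a point with $x_a=w_a$ for $0\leq a\leq3$ and
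$x_{\bar0}=w_0$. This point is fixed by the transposition of $0$ and $\bar0$,
which therefore preserves the closure of the irreducible open set $R^\circ$.
This transposition and the permutations of $0,1,2,3$ generate $\Gamma$, so
$\Gamma$ preserves the closure. Hence it suffices to show that each of a), b),
c) holds on a dense open subset of $R^\circ$. This is clear for a).

For the other two properties we use arcs. Suppose that
$x_0,\dots,x_3\in S_h[[\tau]]$ reduce to a basis of the span of the $c_{ij}$.
By Nakayama's lemma they generate $S_{2h}[[\tau]]$ with coefficients in
$S_h[[\tau]]$. So a solution of \eqref{quadric} modulo $\tau^{n}$ with these
$x_a$ becomes a point of $R^\circ(k[[\tau]])$ after changing the $x_{\bar a}$ by
multiples of $\tau^n$. Let $y,y'$ be as in Lemma \ref{pair}.

b) The condition is open, so it is enough to verify it at the generic point of
one arc. Take
\begin{align*}
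(x_0,x_1,x_2,x_3)&=(c_{00}+\tau y',\ c_{01},\ c_{10},\ c_{11}+\tau y),\\
(x_{\bar0},x_{\bar1},x_{\bar2},x_{\bar3})&\equiv
(c_{11},\ -c_{10},\ 0,\ -\tau y')\mod\tau^2.
\end{align*}
These solve \eqref{quadric} modulo $\tau^2$, and
$$\tau^{-1}(cx_3-cx_{\bar0}-c'x_{\bar3})\equiv cy+c'y'\mod\tau.$$
We can scale $(c,c')$, with entries in an algebraic closure of $k((\tau))$, to be
integral with nonzero reduction. The row $(c_{00},c_{01},c_{10},c_{11},cy+c'y')$
has full reduction by Lemma \ref{pair}. Hence the row in b) is full over the
fraction field.

c) Let $e=1$ if $p\neq2$, and $e=2$ if $p=2$. We claim that for every $g\in S_h$
there is an arc in $R^\circ$ with
$$(x_0,x_1,x_2,x_3)=(w_0+\tau g_1,w_1,w_2,w_3),\qquad
x_{\bar0}\equiv x_0+\tau^eg\mod\tau^{e+1}$$
for some $g_1\in S_h$. For this we need that $x_0(x_0+\tau^eg)$ has coefficients
in $\mathfrak a$ modulo $\tau^{e+1}$. If $p\neq2$, take $g_1=-g/2$. If $p=2$, the
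condition is $g_1^2\equiv w_0g$ modulo $\mathfrak a$. Since $h$ is odd, every
monomial $\mu\in S_h$ becomes a square after multiplication by a suitable
$c_{ij}$, and $c_{ij}\mu\equiv\epsilon_{ij}w_0\mu$. So $w_0g$ is congruent to a
$k$-linear combination of squares, which is a square. This proves the claim.

Take for $r$ and $r'$ the arcs belonging to $g=y$ and $g=y'$. In \eqref{matrix},
subtract the second and sixth columns from the first, and divide it by $\tau^e$.
The reduction of the resulting matrix is full by Lemma \ref{pair}. So
\eqref{matrix} is full on a nonempty open subset of
$R^\circ\times_{S_h^3}R^\circ$, and the first projection of this subset contains
a dense open subset of $R^\circ$.
\proofend

\subsection{Frobenius powers}
Let $\pi:X\to Y$ be a finite surjective morphism from an integral surface, and
put $E_n=H^0(X,\pi^*\O(n,n))$. If $N$ is a power of $p$ and $g$ is a matrix or
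tuple of forms on $Y$, we write $g^{[N]}$ for the result of raising all entries
to the $N$th power and pulling back to $X$.

\begin{lemma}\label{frob}
For all sufficiently large powers $N$ of $p$ and every full matrix $g$, the map
$g^{[N]}:E_{hN}^n\to E_{2hN}^{n'}$ is surjective.
\end{lemma}

\proof
The module $\bigoplus_{j\geq0}E_j$ is finitely generated over $\bigoplus S_j$.
So there is a $c\geq0$ with $E_{j+c}=S_jE_c$ for all $j\geq0$. Let $N>c$. If
$a+a'=2hN-c$, then
$$\lfloor a/N\rfloor+\lfloor a'/N\rfloor\geq2h-2-(c-2)/N>2h-3.$$
Hence every monomial of $S_{2hN-c}$ is divisible by the $N$th power of a monomial
$\mu\in S_{2h-2}$, and $E_{2hN}=\sum_\mu\mu^NE_{2N}$. For a standard basis vector
$\mathbf e$, fullness gives $\mu\mathbf e=gu$ with $u\in S_{h-2}^n$. Then
$\mu^N\mathbf e=g^{[N]}u^{[N]}$, and the lemma follows.
\proofend

\begin{proposition}\label{exists}
Let $r$ be the point of Proposition \ref{model}. For all sufficiently large
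powers $N$ of $p$, the tuple $r^{[N]}$ is a good solution for the line bundle
$M=\pi^*\O(hN,hN)$.
\end{proposition}

\proof
It is a solution because $N$th powers are additive. By symmetry it suffices to
treat the frame $(1,2,3,0)$. Definition \ref{good}a) follows from Proposition
\ref{model}a), b) and Lemma \ref{frob}, since $k$ is perfect.

Let $r'$ be as in Proposition \ref{model}c). In the fiber of $R^\circ\to S_h^3$
through $r$, consider the open set $T$ on which the row
$(x_0,x_1,x_2,x_3,x_{\bar0})$ is full. It is irreducible and contains $r$ and
$r'$. By Lemma \ref{frob} and the tangent computation of Lemma \ref{open}, the
morphism $(-)^{[N]}$ maps $T$ to the smooth locus of a fiber of
$(x_1,x_2,x_3):R\to V^3$. So $r^{[N]}$ and $r'^{[N]}$ are smooth points of the
same irreducible component $T'$ of this fiber.

Suppose that $\theta\in V^\vee$ vanishes on the values of $x_0$ on $T'$. Then it
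vanishes on the $x_0$-components of the tangent vectors of $T'$ at $r^{[N]}$.
These form the kernel of
$$\alpha:V\longrightarrow V_2/(x_0^NV+x_1^NV+x_2^NV+x_3^NV),
\qquad u\mapsto x_{\bar0}^Nu.$$
In the same way, $\theta$ vanishes on the kernel of the map $\alpha'$ attached to
$r'$. By Lemma \ref{frob} applied to \eqref{matrix}, $(\alpha,\alpha')$ is
surjective, so $\ker\alpha+\ker\alpha'=V$ and $\theta=0$. As $T'$ is contained in
the component considered in Definition \ref{good}b), this finishes the proof.
\proofend

\rem
For an ample line bundle of high degree on a surface, $\dim V_2$ is about
$4\dim V$, and the sum in Definition \ref{good}a) has five terms. For $K_4^M$ of
a threefold, one would have six terms and a ratio of $8$. So the method does not
reach transcendence degree $3$.

\section{Surfaces over $\bar\F_p$}
Let $X_0$ be a smooth projective connected surface over $k$ with function field
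$E$. Recall that for an algebraic field extension, the kernel of the induced map
of Milnor $K$-groups is torsion \cite[I \S5]{BT}.

\begin{proposition}\label{position}
Let $g_1,g_2,g_3\in E^\times$. Assume that the supports of their divisors have no
point in common, and that no two of them share a component. Then
$\{g_1,g_2,g_3\}$ is torsion.
\end{proposition}

\proof
Let $A_a^+$ and $A_a^-$ be the divisors of zeros and poles of $g_a$. Choose an
ample line bundle $M_0$ such that all $M_0(-A_a^-)$ are very ample, and choose
general members $B_a\in|M_0(-A_a^-)|$, one after the other. There are sections
$z_a^\pm$ of $M_0$ with divisors $A_a^\pm+B_a$ and with $g_a=z_a^+/z_a^-$. By the
hypothesis and the generality of the $B_a$, none of the eight triples
$(z_1^\pm,z_2^\pm,z_3^\pm)$ has a common zero. Each of them therefore defines a
finite surjective morphism $X_0\to\P^2$.

Let $r=(x_a)$ be the point of Proposition \ref{model}. The morphism
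$(x_1:x_2:x_3):Y\to\P^2$ is finite and surjective as well. Form the eight schemes
$X_0\times_{\P^2}Y$, and let $X$ be an irreducible component of their fiber
product over $X_0$ which dominates $X_0$, with its reduced structure. Then $X$ is
finite over $X_0$. For each choice of signs we obtain a finite surjective
morphism $\pi:X\to Y$, and an isomorphism $M_0|_X\cong\pi^*\O(h,h)$ which carries
the chosen triple to $\pi^*(x_1,x_2,x_3)$.

Let $N$ be a large power of $p$, and $M=M_0^N|_X$. By Proposition \ref{exists},
all eight triples $((z_1^\pm)^N,(z_2^\pm)^N,(z_3^\pm)^N)$ extend to good
solutions for $M$. By Proposition \ref{box}, $N^3\{g_1,g_2,g_3\}$ is torsion in
$K_3^M(k(X))$, hence in $K_3^M(E)$.
\proofend

\begin{theorem}\label{torsion}
If $F$ has transcendence degree at most $2$ over $\F_p$, then $K_n^M(F)$ is
torsion for $n\geq3$.
\end{theorem}

\proof
It suffices to treat a symbol $\{g_1,g_2,g_3\}$. It is defined over a finitely
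generated field. Adjoining variables is injective on Milnor $K$-theory, and
adjoining $k$ is injective up to torsion. So we can assume that $F=E$ is the
function field of a surface over $k$. By resolution of singularities for
surfaces, we can choose $X_0$ such that the divisors of the $g_a$ are supported
on a finite set $\mathcal D$ of curves, no three of which have a common point.

Since $k^\times$ is torsion, we can identify $E^\times\otimes\Q$ with the space
of principal $\Q$-divisors. The symbol is an alternating trilinear map from this
space to $K_3^M(E)\otimes\Q$. Write $g_a=\sum_{D\in\mathcal D}n_{a,D}D$.

Let $W\subseteq\Pic(X_0)\otimes\Q$ be the span of $\mathcal D$, and choose a
basis consisting of classes of line bundles. We represent each basis element
three times as a difference of very ample curves. By Bertini's theorem, we can
arrange that these curves and those of $\mathcal D$ are all distinct and
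irreducible, and that no three of them meet. This gives three linear maps
$\beta_1,\beta_2,\beta_3$ from $W$ to $\Q$-divisors which are sections of the
class map. The $\Q$-divisors $\theta_j(D)=D-\beta_j[D]$ are principal, and
$g_a=\sum_Dn_{a,D}\theta_j(D)$ for every $j$, because $g_a$ has trivial class.
Hence $6\{g_1,g_2,g_3\}$ equals
$$\sum_{D_1,D_2,D_3\in\mathcal D}n_{1,D_1}n_{2,D_2}n_{3,D_3}
\sum_{\sigma\in\mathfrak S_3}
\{\theta_{\sigma(1)}(D_1),\theta_{\sigma(2)}(D_2),\theta_{\sigma(3)}(D_3)\}.$$
If two of the $D_a$ coincide, the terms of the inner sum cancel in pairs. If the
$D_a$ are distinct, each term vanishes by Proposition \ref{position}.
\proofend

\begin{corollary}\label{chow}
Let $Z$ be smooth of pure dimension $d$ over a finite field. Then
$CH^{d+j}(Z,j+2)$ is torsion for all $j\geq1$.
\end{corollary}

\proof
By the niveau spectral sequence, it suffices to show that
$CH^{s+j}(k(z),j+2)$ is torsion for every point $z$ of dimension $s$. This group
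is zero for $s>2$, and it is $K^M_{j+2}(k(z))$ for $s=2$. For $s\leq1$ it is
rationally a summand of $K_{j+2}(k(z))$, which is torsion by the theorems of
Quillen \cite{Qu} and Harder \cite{Ha}.
\proofend

\rem
The corresponding statements for $CH^{d+j}(Z,j)$ and $CH^{d+j}(Z,j+1)$ are due to
Akhtar \cite{Ak}.

\section{Frobenius descent}
In this section $X$, $F$ and $\bar F$ are as in Theorem \ref{structure}, and
$n\geq3$. We use two comparison theorems for smooth schemes over a field. Motivic
and \'etale cohomology with coefficients $\Z/l^r(n)$, $l\neq p$, agree in degrees
at most $n$ \cite{Vo}. Moreover $\Z/p(n)\cong\Omega^n_{\log}[-n]$ \cite{GL}, and
this is zero on a surface over a perfect field.

Let $U$ be $X$ or the spectrum of $F$ or $\bar F$, with $n=3$ in the first case.
By Theorem \ref{torsion} and Corollary \ref{chow}, $H^n_\M(U,\Z(n))$ is torsion.
The coefficient sequence thus becomes
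\begin{equation}\label{coeff}
0\to H^{n-1}_\M(U,\Z(n))\otimes\Q/\Z\to H^{n-1}_\et(U,\Q/\Z'(n))
\to H^n_\M(U,\Z(n))\to0.
\end{equation}
With torsion coefficients, the Galois cohomology of $\F_q$ is computed by the
cone of $\varphi-1$. As in \cite[\S2]{G11}, we obtain exact sequences
\begin{equation}\label{descent}
0\to H^{i-1}_\et(\bar F,\Q/\Z'(n))_G\to H^i_\et(F,\Q/\Z'(n))
\to H^i_\et(\bar F,\Q/\Z'(n))^G\to0.
\end{equation}

\begin{lemma}\label{coinv}
The groups $H^i_\et(\bar F,\Q/\Z'(n))_G$ vanish for all $i$.
\end{lemma}

\proof
The argument goes back to Tate \cite{Tate}. The field $\bar F$ has cohomological
dimension $2$, so we can assume that $i\leq2$. The norm residue isomorphism gives
$$H^i_\et(\bar F,\Q/\Z'(n))\cong K_i^M(\bar F)\otimes\Q/\Z'(n-i).$$
Every $a\in K_i^M(\bar F)$ is fixed by some power $\varphi^s$, $s>0$. On the
divisible group $a\otimes\Q/\Z'(n-i)$, the operator $\varphi^s-1$ is
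multiplication by $q^{-s(n-i)}-1\neq0$, hence surjective. So this group lies in
the image of $\varphi-1$.
\proofend

\noindent{\it Proof of Theorem \ref{main}.}
In view of Theorem \ref{torsion}, it remains to show vanishing for $n\geq4$. As
before, we can assume that $F$ is finitely generated of transcendence degree $2$,
hence as in this section. The group $H^{n-1}_\et(F,\Q/\Z'(n))$ vanishes by
\eqref{descent} and Lemma \ref{coinv}, because $n-1>2$. By \eqref{coeff}, so does
$K_n^M(F)=H^n_\M(F,\Z(n))$.
\proofend

\noindent{\it Proof of Theorem \ref{structure}.}
a) We first show that the left hand term of \eqref{coeff} vanishes for $\bar F$
and $n=3$. An element $a\in H^2_\M(\bar F,\Z(3))$ comes from an open subscheme $U$
of $X$ over some $\F_{q^s}$. For $l\neq p$, the image of $a\otimes\Q_l/\Z_l$ in
$H^2_\et(\bar U,\Q_l/\Z_l(3))$ is divisible and fixed by $\varphi^s$. The weights
of $H^2_\et(\bar U,\Q_l(3))$ are at most $-2$ by Deligne \cite{De}. Hence the
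invariants of $\varphi^s$ in $H^2_\et(\bar U,\Q_l/\Z_l(3))$ are finite, and the
image is zero. We conclude that
$$K_3^M(\bar F)\cong H^2_\et(\bar F,\Q/\Z'(3))\cong
K_2^M(\bar F)\otimes\bar\F_q^\times,$$
and the coinvariants vanish by Lemma \ref{coinv}. By the same lemma and
\eqref{descent}, $H^2_\et(F,\Q/\Z'(3))$ is the group of invariants. In particular
it injects into $H^2_\et(\bar F,\Q/\Z'(3))$, so the first map of \eqref{coeff} is
zero for $F$ as well. This gives $K_3^M(F)\cong K_3^M(\bar F)^G$.

b) The group $H^i_\et(X,\Q/\Z'(n))$ is finite for $i\neq2n,2n+1$
\cite[Thm.~2]{CTSS}. So for $U=X$ and $n=3$, the divisible group on the left of
\eqref{coeff} is zero, which proves the first assertion. In the niveau spectral
sequence, the only differential leaving the kernel of the tame symbol takes
values in a subquotient of $\bigoplus_{x\in X_{(0)}}H^0_\M(k(x),\Z(1))=0$. Hence
this kernel is a quotient of $H^3_\M(X,\Z(3))$.
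\proofend

\begin{thebibliography}{99}
\bibitem{Ak} {\sc R.Akhtar}, Zero-cycles on varieties over finite fields.
Comm. Algebra 32 (2004).

\bibitem{BT} {\sc H.Bass, J.Tate}, The Milnor ring of a global field.
Algebraic $K$-theory II, 349--446, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{BF} {\sc H.Brenner, H.Fischbacher-Weitz}, Generic bounds for Frobenius
closure and tight closure. Amer. J. Math. 133 (2011).

\bibitem{CTSS} {\sc J.-L.Colliot-Th\'el\`ene, J.-J.Sansuc, C.Soul\'e}, Torsion
dans le groupe de Chow de codimension deux. Duke Math. J. 50 (1983), 763--801.

\bibitem{De} {\sc P.Deligne}, La conjecture de Weil II. Publ. Math. IHES 52
(1980), 137--252.

\bibitem{ES} {\sc B.Efron, C.Stein}, The jackknife estimate of variance.
Ann. Statist. 9 (1981), 586--596.

\bibitem{Ga} {\sc H.Garland}, $p$-adic curvature and the cohomology of discrete
subgroups of $p$-adic groups. Ann. of Math. 97 (1973), 375--423.

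\bibitem{G98} {\sc T.Geisser}, Tate's conjecture, algebraic cycles and rational
$K$-theory in characteristic $p$. $K$-Theory 13 (1998), 109--122.

\bibitem{G11} {\sc T.Geisser}, Finite generation conjectures for cohomology over
finite fields. arXiv preprint, 2011.

\bibitem{GL} {\sc T.Geisser, M.Levine}, The $K$-theory of fields in
characteristic $p$. Invent. Math. 139 (2000), 459--493.

\bibitem{EGA} {\sc A.Grothendieck}, \'El\'ements de g\'eom\'etrie alg\'ebrique IV,
troisi\`eme partie. Publ. Math. IHES 28 (1966).

\bibitem{GKR} {\sc R.Gupta, A.Krishna, J.Rathore}, Motivic cohomology and
$K$-groups of varieties over higher local fields. arXiv:2603.21000.

\bibitem{Ha} {\sc G.Harder}, Die Kohomologie $S$-arithmetischer Gruppen \"uber
Funktionenk\"orpern. Invent. Math. 42 (1977), 135--175.

\bibitem{HS} {\sc T.Hiranouchi, R.Sugiyama}, Divisibility and torsion in higher
Chow groups over arithmetic fields. arXiv:2609.11178.

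\bibitem{Jo} {\sc J.-P.Jouanolou}, Th\'eor\`emes de Bertini et applications.
Progress in Math. 42, Birkh\"auser, 1983.

\bibitem{Kahn} {\sc B.Kahn}, \'Equivalences rationnelle et num\'erique sur
certaines vari\'et\'es de type ab\'elien sur un corps fini.
Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 977--1002.

\bibitem{Ko} {\sc J.Koll\'ar}, Fundamental groups of rationally connected
varieties. Michigan Math. J. 48 (2000), 359--368.

\bibitem{LW} {\sc S.Lang, A.Weil}, Number of points of varieties in finite
fields. Amer. J. Math. 76 (1954), 819--827.

\bibitem{Mi} {\sc J.Milnor}, Algebraic $K$-theory and quadratic forms.
Invent. Math. 9 (1970), 318--344.

\bibitem{Qu} {\sc D.Quillen}, On the cohomology and $K$-theory of the general
linear groups over a finite field. Ann. of Math. 96 (1972), 552--586.

\bibitem{So} {\sc C.Soul\'e}, Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur
un corps fini. Math. Ann. 268 (1984), 317--345.

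\bibitem{Tao} {\sc T.Tao}, Expanding polynomials over finite fields of large
characteristic, and a regularity lemma for definable sets.
Contrib. Discrete Math. 10 (2015), 22--98.

\bibitem{Tate} {\sc J.Tate}, Symbols in arithmetic. Actes du Congr\`es
International des Math\'ematiciens (Nice, 1970), Tome 1, 201--211.

\bibitem{Vo} {\sc V.Voevodsky}, On motivic cohomology with $\Z/l$-coefficients.
Ann. of Math. 174 (2011), 401--438.
\end{thebibliography}
\end{document}
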